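\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\Qb}{\overline{\mathbf Q}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\ord}{ord}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform bound for automorphisms of H\'enon type]{Uniform bound on common periodic points for all plane polynomial automorphisms of H\'enon type}
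\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be complex plane polynomial automorphisms of H\'enon type, of degree at most $d$. We prove that if $\Per(f)\cap\Per(g)$ is finite, then its cardinality is bounded in terms of $d$ alone, and we determine exactly when it is infinite. This removes the restrictions on the family and on the Jacobians from a theorem of Abboud and Zhang. We also prove uniform Manin--Mumford and Bogomolov theorems for plane curves, and for subvarieties of $(\A^2)^m$ under products of such maps, at most one of which has a curve of symmetry. This confirms a uniformity conjecture of Dujardin and Favre.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
An automorphism $f\in\Aut(\A^2_\C)$ is of \emph{H\'enon type} if its dynamical degree $\lambda(f)=\lim(\deg f^n)^{1/n}$ exceeds $1$. Two such maps have a \emph{common iterate} if $f^N=g^M$ for nonzero integers $N,M$ of either sign. We put
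\[
\Conj(f,g)=\{\phi\in\Aut(\A^2): \phi f^a=g^b\phi\text{ for some }a,b\ge1\}.
\]

Abboud and Zhang \cite{AZ} bounded the number of common periodic points along a one-parameter family of pairs of regular automorphisms over a number field. They need a condition on the Jacobians, and their constant depends on the family. We treat all pairs at once. Without a condition on the Jacobians, one has to take symmetries into account.

A \emph{mirror} of $f$ is an irreducible curve fixed pointwise by an involution $\sigma\in\Aut(\A^2)$ with $\sigma f^a\sigma=f^{-a}$ for some $a\ge1$. Mirrors can only exist if $\Jac(f)$ is a root of unity, and each one contains infinitely many periodic points \cite[Proposition 7.1]{DF}. A mirror $C$ of $f$ is \emph{shared} with $g$ if some $\phi\in\Conj(f,g)$ fixes $C$ pointwise. In that case $C$ is a mirror of $g$ and $C\cap\Per(f)=C\cap\Per(g)$.

\begin{bigthm}\label{A}
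For every $d\ge2$ there is a constant $D=D(d)$ such that any two automorphisms $f,g$ of $\A^2_\C$ of H\'enon type and of degree at most $d$ satisfy one of the following.
\begin{enumerate}
\item $f^N=g^M$, with $1\le M\le d^3$ and $1\le|N|\le d^4$.
\item There are a set $E$ of at most $D$ points and shared mirrors $C_1,\dots,C_k$, $k\ge0$, of total degree at most $D$, such that
\[
\Per(f)\cap\Per(g)=E\cup\bigcup_{j=1}^k\bigl(C_j\cap\Per(f)\bigr).
\]
\end{enumerate}
In particular $\#(\Per(f)\cap\Per(g))\le D$ whenever this set is finite. It is finite if $f$ and $g$ have no common iterate and one of their Jacobians is not a root of unity.
\end{bigthm}

Shared mirrors do occur. Take
\[
f(x,y)=(y,y^2-x),\qquad \phi_b(x,y)=(x,y)+b(x-y)(1,1),\qquad g_b=\phi_bf\phi_b^{-1}.
\]
The diagonal is a mirror of $f$, for $\sigma(x,y)=(y,x)$, and $\phi_b$ fixes it pointwise. So $f$ and $g_b$ have infinitely many common periodic points. A common iterate would force $\phi_b$ to preserve the pair of indeterminacy points $\{[1:0:0],[0:1:0]\}$, which happens only for $b=0$. Thus \cite[Conjecture 3]{DF}, which predicts a common iterate as soon as there are infinitely many common periodic points, is false as stated. Theorem~\ref{A} shows that shared mirrors account for all counterexamples.

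Dujardin and Favre also conjectured that, if $|\Jac(f)|\ne1$, the number of periodic points on a curve $C$ is bounded in terms of $\deg f$, $\deg C$ and $\Jac(f)$ \cite[Conjecture 2]{DF}. This holds in a stronger form.

\begin{bigthm}\label{B}
Let $f$ be of H\'enon type and let $C\subset\A^2_\C$ be an irreducible curve which is not a mirror of $f$. Then $\#(C\cap\Per(f))$ is bounded in terms of $\deg f$ and $\deg C$ only.
\end{bigthm}

This is the case $m=1$ of a result on products $F=f_1\times\dots\times f_m$ of maps of H\'enon type. A \emph{block} on $I\subset\{1,\dots,m\}$ is a variety $\{(\phi_i(z))_{i\in I}:z\in V\}\subset(\A^2)^I$ where, for some $j\in I$, the set $V$ is $\A^2$ or a mirror of $f_j$, and each $\phi_i$ lies in $\Conj(f_j,f_i)\cup\Conj(f_j,f_i^{-1})$. A subvariety of $(\A^2)^m$ is \emph{weakly special} if it is a product of blocks and points along a partition of $\{1,\dots,m\}$. It is \emph{special} if these points are periodic.

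\begin{bigthm}\label{C}
Let $f_1,\dots,f_m$ be of H\'enon type and of degree at most $d$, and assume that at most one of them has a mirror. Let $X\subset(\A^2_\C)^m$ be an irreducible subvariety of degree at most $e$. Then the Zariski closure of $X\cap\Per(F)$ is a finite union of special subvarieties, of total degree bounded in terms of $m,d,e$.
\end{bigthm}

\begin{rmk}
(1) Over $\Qb$ we obtain the same bounds for points of small canonical height, with a gap that grows linearly with the height of the maps (Theorem~\ref{small}).

(2) The constants $D$ are not explicit. We have not removed the hypothesis on mirrors from Theorem~\ref{C}. It is used only to find a branch along which several coordinates go to infinity together.
\end{rmk}

\subsection{Background and strategy}
DeMarco, Krieger and Ye \cite{DKY} conjectured a uniform bound on the common preperiodic points of two rational maps. After the work of Mavraki--Schmidt \cite{MS} and DeMarco--Mavraki \cite{DM1}, this was proved by Gong--Yap \cite{GY} for polynomials and by Ji--Yap \cite{JY} in general, by means of non-archimedean rigidity theorems. See also \cite{DM2}. Theorem~\ref{C} is an analogue of the theorem of Ji and Yap on $(\P^1)^n$.

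For plane automorphisms, Dujardin and Favre \cite{DF} proved finiteness statements when $|\Jac(f)|\ne1$. Gauthier and Zhang \cite{GZ} recently proved that an irreducible curve with infinitely many periodic points is a mirror. Theorem~\ref{B} is the uniform version of their theorem. They obtain a multiplicative relation between B\"ottcher coordinates on a branch at infinity, deduce from Xie's algebraicity criterion \cite{Xie} that an orbit of $f\times f^{-1}$ is not dense, and show that its closure gives a symmetry.

The last two steps of that argument have counterparts here. We use them to prove that the \emph{first derivatives} of the Green functions, in space and in the parameter, are algebraically independent along a branch at infinity (Theorem~\ref{indep}). The proof is by Mahler's method \cite{Ni}. This takes the place of the rigidity theorems above, and it gives non-degeneracy of fibered powers over a base of any dimension.

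Fibered powers are used as in \cite{DGH,MS,DM1,AZ}. We pass from non-degeneracy to a height inequality by arithmetic bigness, an idea of Yuan \cite{Y2}. As in \cite{AZ}, an intersection number is bounded below by a local integral. Here the integral is taken near a point where all Green functions are positive, so no analysis on Julia sets is needed.

\section{Normal forms, Green functions and heights}

\subsection{Normal forms}\label{nf}
A \emph{normal form} is a composition $f=H_r\circ\dots\circ H_1$, where $H_j(x,y)=(y,p_j(y)-a_jx)$, $a_j\ne0$, and $p_j$ is monic of degree $d_j\ge2$ with no term of degree $d_j-1$. Its degree is $\lambda=\lambda(f)=d_1\cdots d_r$. Positive iterates of normal forms are normal forms.

Over $\C$ or $\Qb$, every $f$ of H\'enon type has a conjugate $\psi f\psi^{-1}$ in normal form \cite[Theorem 2.6]{FM}. One can take $\deg\psi\le\deg f$: up to affine factors $\psi$ is a subword of a reduced word for $f$, and degrees multiply along reduced words \cite[Theorem 2.1]{FM}. Recall also that $\deg f^{-1}=\deg f$.

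Let $f$ be a normal form. Extend $p_n,a_n,d_n$ to $n\in\Z$ with period $r$, and define polynomials by $x_0=x$, $x_1=y$ and
\begin{equation}\label{rec}
x_{n+1}=p_n(x_n)-a_nx_{n-1}\qquad(n\in\Z).
\end{equation}
Each pair $(x_n,x_{n+1})$ is a coordinate system, and $x_n\circ f=x_{n+r}$. The top homogeneous part of $x_n$ is $y^{d_1\cdots d_{n-1}}$ for $n\ge1$, and a multiple of $x^{d_{n+1}\cdots d_0}$ for $n\le0$. So the top parts of the finite products
\[
\mathbf x^e=\prod_n x_n^{e_n},\qquad 0\le e_n<d_n,
\]
run exactly once through the monomials $x^iy^j$, up to scalars. Hence the $\mathbf x^e$ form a basis of $\C[x,y]$, and the degree of a polynomial is the largest degree of a basis element occurring in it. The map $f^*$ permutes this basis, and $\{1\}$ is its only finite orbit.

\begin{lem}\label{branch}
Let $z\in\A^2(\C((t)))$ have a pole, and put $\delta_n=\max(0,-\ord x_n(z))$. Then $\delta_{n+1}=d_n\delta_n>0$ for all large $n$.
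\end{lem}
\begin{proof}
A sequence of non-negative integers cannot decrease forever, so $\delta_n\ge\delta_{n-1}$ for some $n$. Then $\delta_n>0$, because $(x_{n-1},x_n)$ is a coordinate system. Now \eqref{rec} gives $\delta_{n+1}=d_n\delta_n$, and we continue by induction.
\end{proof}

The next lemma is a form of the uniqueness of normal forms \cite{FM,La}.

\begin{lem}\label{conj}
Let $f,g$ be normal forms with sequences $(x_n),(y_n)$, and let $\phi\in\Conj(f,g)$. Then there are $j\in\Z$ and $\zeta_n\in\C^*$ with $y_n\circ\phi=\zeta_nx_{n+j}$ for all $n$. Each value of $j$ occurs for fewer than $\lambda(g)^2$ maps $\phi$.
\end{lem}
\begin{proof}
By Jung's theorem, the subspaces $\langle1,P\rangle$ and $\langle1,P,Q\rangle$, for $(P,Q)\in\Aut(\A^2)$, are the vertices of a tree whose edges are the inclusions. The vertices $\langle1,x_n\rangle$ and $\langle1,x_n,x_{n+1}\rangle$ form a line translated by $f^*$. This line is therefore the oriented axis of every positive iterate of $f$. As $\phi^*$ maps the oriented axis of $g$ to that of $f$, we have $y_n\circ\phi=\zeta_nx_{n+j}+\beta_n$.

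Insert this in the recurrence of $g$, whose data we denote with primes, and compare with \eqref{rec}. The polynomials being monic and centered, we find
\[
\zeta_{n+1}=\zeta_n^{d'_n},\qquad \beta_n=0,\qquad \zeta_{n+1}a_{n+j}=\zeta_{n-1}a'_n .
\]
So $\zeta_0^{d'_0d'_1-1}=a'_1/a_{j+1}$, and $(j,\zeta_0)$ determines $\phi$.
\end{proof}

\begin{cor}\label{conjcor}
Let $f,g$ be of H\'enon type and of degree at most $d$.
\begin{enumerate}
\item $\Conj(f,g)$ has finitely many elements of each degree.
\item If $f,g$ have a common iterate, then $f^N=g^M$ with $1\le M\le d^3$ and $1\le|N|\le d^4$.
\item An irreducible subvariety of positive dimension fixed pointwise by some $\sigma\in\Conj(f,f^{-1})$ is a mirror of $f$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) After passing to normal forms, a bound on $\deg\phi$ bounds $|j|$.

For the rest, assume that $f$ is a normal form. Note that $a=b$ whenever $f^a$ is conjugate to $f^{\pm b}$ with $a,b\geq 1$.

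(2) The map $g$ belongs to the group $\Conj(f,f)$. On this group $j$ is a homomorphism to $\Z$, with kernel of order less than $d^2$, and $j(f)=r\le d$. So $\langle f\rangle$ has index at most $d^3$, and $g^M=f^N$ for some $1\le M\le d^3$. Dynamical degrees give $N\ne0$ and $2^{|N|}\le d^M$.

(3) Since $\sigma$ is not the identity, the subvariety is a curve. As $\sigma^2\in\Conj(f,f)$, we have $x_n\circ\sigma^2=\zeta_nx_{n+j}$, hence $x_n=\zeta_nx_{n+j}$ on the curve. Lemma~\ref{branch}, at a branch at infinity, gives $j=0$ and $\zeta_n=1$ for large $n$. So $\sigma^2$ is the identity.
\end{proof}

\subsection{Green functions in a family}\label{green}
For a normal form $f$ let $G=\lim\lambda^{-n}\log^+\|f^n\|$. We recall some classical facts \cite{BS,HO}, regarding $G$ as a function of the point and of the coefficients of $f$.

In the coordinates $(u,v)=(x/y,1/y)$ the origin is an attracting fixed point of $f$. Its basin in $\C^2$ is $\{G>0\}$. Writing $x_{r+1}=y^\lambda(1+vq(u,v))$ with $q$ a polynomial, we have near the origin
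\[
G=\log|y|+\operatorname{Re}\ell,\qquad \ell=\sum_{n\ge0}\lambda^{-n-1}\log(1+vq)\circ f^n .
\]
Here $\ell$ is divisible by $v$, and is holomorphic in $(u,v)$ and in the coefficients. Thus, jointly in all variables, the set $\{G>0\}$ is open, $G$ is pluriharmonic on it, and the limit defining $G$ is locally uniform on it.

A \emph{deformation} of $f$ is a tangent vector $(\dot p_j,\dot a_j)_j$ to the space of normal forms with the same $d_1,\dots,d_r$. So $\deg\dot p_j\le d_j-2$. A dot denotes the holomorphic derivative along this vector, with $(x,y)$ fixed. On $\{G>0\}$ put
\[
A=2\partial_xG,\qquad B=2\partial_yG,\qquad \Theta=2\dot G .
\]
These functions extend holomorphically to $(u,v)=(0,0)$, and $B=v+O(v^2)$. In particular $B$ is not a polynomial in $x,y$. Differentiating $G\circ f^n=\lambda^nG$ gives
\begin{equation}\label{fe}
\lambda^n(A,B)=\bigl((A,B)\circ f^n\bigr)Df^n,\qquad
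\lambda^n\Theta=\Theta\circ f^n+\bigl((A,B)\circ f^n\bigr)\cdot(\dot x_{rn},\dot x_{rn+1}).
\end{equation}

\subsection{Canonical heights}
Let $h$ be the absolute logarithmic Weil height on affine space. For $f$ of H\'enon type over $\Qb$, set
\[
\hat h_f(z)=\limsup_{n\to\infty}\lambda(f)^{-n}\bigl(h(f^nz)+h(f^{-n}z)\bigr).
\]
This vanishes on $\Per(f)$. Clearly
\begin{equation}\label{hconj}
\hat h_{f^{-1}}=\hat h_f,\qquad \hat h_{\psi f\psi^{-1}}\circ\psi\le(\deg\psi)\,\hat h_f .
\end{equation}
For a normal form, the two sequences $\lambda^{-n}h(f^{\pm n}z)$ converge \cite{Ka}, so $\hat h_f\circ f^l\le\lambda^l\hat h_f$ for $l\ge0$. Let $h_0(f)$ be the height of the vector formed by the $a_j$ and the coefficients of the $p_j$.

\begin{lem}\label{hcomp}
There is $c=c(d)$ such that, for every normal form $f$ over $\Qb$ of degree at most $d$, every $z\in\A^2(\Qb)$ and every $l\ge0$,
\[
h(f^lz)\le\lambda^l\hat h_f(z)+c\,(1+h_0(f)).
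\]
\end{lem}
\begin{proof}
It suffices to treat $l=0$. Fix a place of a field of definition. Let $R$ be the maximum of $1$, the $|a_j|^{\pm1}$ and the absolute values of the coefficients of the $p_j$, multiplied by $2d$ if the place is archimedean. If $|x_n|>R$ and $|x_n|\ge|x_{n\mp1}|$ at $z$, then \eqref{rec} gives $|x_{n\pm1}|\ge|x_n|^{d_n}/R$. Hence $|x_{n\pm1}|>|x_n|$ and $|x_{n\pm1}|/R\ge(|x_n|/R)^{d_n}$. Starting from the larger of $|x_0|,|x_1|$, we get for all $n\ge0$
\[
\log^+\|z\|\le\log R+\lambda^{-n}\bigl(\log^+\|f^nz\|+\log^+\|f^{-n}z\|\bigr).
\]
Sum over the places and let $n\to\infty$.
\end{proof}

\subsection{Hermitian line bundles}
Let $\mathcal Y$ be a normal projective arithmetic variety with smooth generic fiber of dimension $n$. A Hermitian $\Q$-line bundle with a smooth metric is \emph{nef} if it is relatively nef and its curvature and its height function are non-negative. It is \emph{effective} if a positive multiple has a nonzero section of norm at most $1$. We use two results.

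First, if $\bar L_1,\dots,\bar L_n$ are nef and $s\neq0$ is a section of $\bar L_0$ of norm at most $1$, then
\begin{equation}\label{pos}
\bar L_0\cdot\bar L_1\cdots\bar L_n\ge\int_{\mathcal Y(\C)}-\log\|s\|\;c_1(\bar L_1)\cdots c_1(\bar L_n)\ge0 .
\end{equation}
Indeed the omitted term is the intersection number of nef bundles on $\operatorname{div}(s)$, which is non-negative \cite{Zh}.

\begin{thm}[{Yuan \cite[Theorem 2.2]{Y1}}]\label{yuan}
If $\bar L,\bar M$ are nef and $\bar L^{n+1}>(n+1)\bar L^n\cdot\bar M$, then $\bar L-\bar M$ is effective. In particular $h_{\bar L}\ge h_{\bar M}$ on a dense Zariski open set.
\end{thm}

Yuan states this for ample bundles. The nef case follows by adding the same small ample $\Q$-bundle to both.

\section{Invariant subvarieties}

In this section and the next we work over $\C$.

\subsection{Products}
The two statements below extend \cite[\S2]{GZ}, which treats $f\times f^{-1}$.

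\begin{lem}\label{graph}
Let $\Phi\in\Aut(\A^n)$ have no periodic hypersurface. Let $T$ be $\P^1$ or an affine space, and let $\hat\Phi$ be an automorphism of $\A^n\times T$ lying over $\Phi$. Let $V$ be an irreducible $\hat\Phi$-periodic subvariety of dimension $n$ which dominates $\A^n$. Then $V$ is the graph of a rational map to $T$. This map is polynomial if $T$ is an affine space.
\end{lem}
\begin{proof}
The largest open set $U\subset\A^n$ over which $V\to\A^n$ is finite \'etale is nonempty and $\Phi$-periodic. Its complement thus has codimension at least two. So $U$ is simply connected, and the connected cover $V|_U\to U$ is an isomorphism. Regular functions on $U$ are polynomials.
\end{proof}

\begin{prop}\label{inv}
Let $F=f_1\times\dots\times f_m$ be a product of normal forms.
\begin{enumerate}
\item $F$ has no periodic hypersurface.
\item Let $Z\subsetneq(\A^2)^m$ be irreducible and invariant, with nonconstant projections $\pi_1,\dots,\pi_m$. Then $\pi_j=\phi\circ\pi_i$ on $Z$, for some $i\ne j$ and $\phi\in\Conj(f_i,f_j)$.
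\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $P\circ F^N=cP$. Expand $P$ in the tensor product of the bases of \S\ref{nf}. The elements that occur form a finite set stable under $(F^N)^*$, so $P$ is constant.

(2) Project to a minimal set of factors whose product $Z$ does not dominate. We may thus assume that $Z$ dominates every product of $m-1$ factors. By (1), $m\ge2$ and $\dim Z=2m-2$. By Lemma~\ref{graph}, each $\pi_i$ is on $Z$ a polynomial function of the others. Hence the fiber of $Z$ over a point $p$ of the last $m-2$ factors is the graph of an automorphism $\phi_p$, depending polynomially on $p$.

If $p$ is periodic, then $\phi_p\in\Conj(f_1,f_2)$. By Corollary~\ref{conjcor}(1), only finitely many $\phi_p$ arise in this way. Periodic points are Zariski dense \cite{BLS}, so $\phi_p$ does not depend on $p$.
\end{proof}

\subsection{The cotangent bundle}
Fix a normal form $f$ and a deformation. Part (1) of the next lemma also follows from Brunella's theorem that $f$ preserves no algebraic foliation \cite{Br}.

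\begin{lem}\label{vf}
Let $\xi$ be a polynomial vector field on $\A^2$.
\begin{enumerate}
\item If $Df\,\xi=c\,\xi\circ f$ with $c\in\C^*$, then $\xi=0$.
\item If $Df\,\xi+\dot f=\xi\circ f$, then the deformation is zero.
\end{enumerate}
\end{lem}
\begin{proof}
Take the zero deformation in (1), and $c=1$ in (2). Put $\eta_n=dx_n(\xi)+\dot x_n$. The chain rule gives $\eta_{n+r}=c\,\eta_n\circ f$, and clearly $\deg\eta_n\le\deg x_n+O(1)$. So if $\mathbf x^e$ occurs in $\eta_n$, then
\[
\sum_ke_k\deg x_{k+lr}\le\deg x_{n+lr}+O(1)\qquad(l\in\Z).
\]
Letting $l\to+\infty$ gives $e_n\le1$ and $e_k=0$ for $k>n$. Letting $l\to-\infty$ gives $e_k=0$ for $k<n$. Thus $\eta_n=\alpha_nx_n+\beta_n$ with constants $\alpha_n,\beta_n$. Differentiating \eqref{rec},
\[
\eta_{n+1}=p_n'(x_n)\eta_n-a_n\eta_{n-1}+\dot p_n(x_n)-\dot a_nx_{n-1}.
\]
In the coordinates $(x_{n-1},x_n)$, the coefficients of $x_n^{d_n}$, $x_n^{d_n-1}$ and $x_{n-1}$ give
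\[
\alpha_{n+1}=d_n\alpha_n,\qquad\beta_n=0,\qquad a_n(\alpha_{n+1}-\alpha_{n-1})=\dot a_n .
\]
In (1) we get $d_nd_{n-1}\alpha_{n-1}=\alpha_{n-1}$. In (2) we get $\lambda\alpha_n=\alpha_{n+r}=\alpha_n$. In both cases all the $\eta_n$ vanish. So $\xi=(\eta_0,\eta_1)=0$, $\dot p_n=0$ and $\dot a_n=0$.
\end{proof}

\begin{prop}\label{germs}
The germs $A,B\in\C[[u,v]]$ are algebraically independent over $\C(u,v)=\C(x,y)$. If the deformation is nonzero, so are $A,B,\Theta$.
\end{prop}
\begin{proof}
Define $\hat f\in\Aut(\A^2\times\A^2)$ by $\hat f(z,\zeta)=(f(z),\zeta')$, where $\zeta'=\lambda\zeta\,Df(z)^{-1}$.

We claim that $\hat f$ has no periodic hypersurface. Otherwise, take the part of top degree in $\zeta$ of its equation, and then an irreducible factor. This gives an irreducible $P$, homogeneous in $\zeta$, with $P\circ\hat f^N=cP$ for some $N\geq1$. By Proposition~\ref{inv}(1), $P$ involves $\zeta$. So it defines a periodic surface in $\A^2\times\P^1$ dominating $\A^2$. By Lemma~\ref{graph}, $P=\zeta\cdot\xi(z)$ for a polynomial vector field $\xi\neq0$. Then $Df^N\xi$ is a constant multiple of $\xi\circ f^N$, contrary to Lemma~\ref{vf}(1).

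The Zariski closure in $\A^4$ of the graph of the germ $(A,B)$ is irreducible, dominates $\A^2$, and is $\hat f$-invariant by \eqref{fe}. Its dimension is not $3$, by the claim. It is not $2$, by Lemma~\ref{graph}, since $B$ is not a polynomial. This proves the first assertion.

Suppose that $\Theta$ is algebraic over $\C(x,y,A,B)$. The closure in $\A^5$ of the graph of $(A,B,\Theta)$ has dimension $4$ and dominates $\A^4$. It is invariant under
\[
(z,\zeta,\theta)\mapsto\bigl(f(z),\zeta',\lambda\theta-\zeta'\cdot\dot f(z)\bigr).
\]
By Lemma~\ref{graph} it is the graph of a polynomial $Q(z,\zeta)$, and $Q\circ\hat f=\lambda Q-\zeta'\cdot\dot f$. Write the part of $Q$ of degree one in $\zeta$ as $-\zeta\cdot\xi(z)$. Since $\lambda\zeta=\zeta'Df$, we get $\xi\circ f=Df\,\xi+\dot f$. By Lemma~\ref{vf}(2) the deformation is zero.
\end{proof}

\section{Algebraic independence along a branch}

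Let $X$ be an irreducible variety. A \emph{pair} on $X$ consists of an automorphism $f$ of H\'enon type and a map $\pi:X\to\A^2$. Two pairs $(f,\pi)$ and $(g,\pi')$ are \emph{equivalent} if $\pi'=\phi\circ\pi$ for some $\phi\in\Conj(f,g)$.

Let $\Gamma$ be an irreducible curve and $L=\C(\Gamma)$. Fix a place of $L$, with uniformizer $t$, so that $L\subset\C((t))$. The degree of $a\in L$ is its number of poles, with multiplicity. Thus $\ord a\le\deg a$ if $a\ne0$. If $z\in\A^2(L)$ has a pole at $t=0$, then Lemma~\ref{branch} and \eqref{fe} show that $G(z(t))>0$ for small $t\ne0$, and that $A(z),B(z),\Theta(z)$ are convergent Laurent series.

\begin{thm}\label{indep}
Let $f_1,\dots,f_m$ be normal forms, each with a deformation. Let $z_1,\dots,z_m\in\A^2(L)$ each have a pole at $t=0$, and suppose that the pairs $(f_i,z_i)$ are pairwise inequivalent. Then the series $A_i(z_i)$ and $B_i(z_i)$, $1\le i\le m$, together with the $\Theta_i(z_i)$ for which the deformation of $f_i$ is nonzero, are algebraically independent over $L$.
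\end{thm}

The degrees $\lambda_i$ may be multiplicatively independent, so we iterate the maps at different speeds. For $\nu\in\Z^m$ put $F^\nu=f_1^{\nu_1}\times\dots\times f_m^{\nu_m}$, and let $\nu(k)=(\lfloor k/\log\lambda_i\rfloor)_i$ for integers $k\geq 0$. Let $\Gamma_0\subset(\A^2)^m$ be the closure of the image of $\Gamma$.

\begin{lem}\label{dense}
Under these hypotheses, $\bigcup_{k\ge k_0}F^{\nu(k)}(\Gamma_0)$ is Zariski dense in $(\A^2)^m$ for every $k_0$.
\end{lem}
\begin{proof}
The closures of these sets decrease with $k_0$, so for large $k_0$ they all equal one set $Z_\infty$. Fix such a $k_0$ and a component $Z$ of $Z_\infty$ of maximal dimension. The curves $F^{\nu(k)}(\Gamma_0)$, $k\ge k_0$, which lie in $Z$ are dense in $Z$.

Fix $l\ge0$. We have $\nu(k+l)-\nu(k)\in\nu(l)+\{0,1\}^m$. So one value $\mu(l)$ of this difference is taken on a subfamily of curves which is still dense in $Z$. Then $F^{\mu(l)}(Z)$ is contained in $Z_\infty$, and is one of its components. Some component is obtained for infinitely many $l$. Hence $F^\mu(Z)=Z$ for some $\mu$ with positive entries.

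If $Z\ne(\A^2)^m$, apply Proposition~\ref{inv}(2) to $F^\mu$ and restrict to a curve $F^{\nu}(\Gamma_0)\subset Z$. We get $z_j=f_j^{-\nu_j}\phi f_i^{\nu_i}(z_i)$ with $i\neq j$ and $\phi\in\Conj(f_i,f_j)$. This contradicts inequivalence.
\end{proof}

The next lemma is a function field version of the lifting theorems of Mahler's method \cite{Ni}. It is close to \cite[Theorem 1.4]{Xie}.

\begin{lem}\label{lift}
Let $N_k>0$ and $\kappa>0$. Let $\alpha_k\in L^n$ have coordinates of degree $O(N_k)$ and of order at least $\kappa N_k$. Assume that for each nonzero $Q\in\C[Z]=\C[Z_1,\dots,Z_n]$ there are infinitely many $k$ with $Q(\alpha_k)\ne0$. Let $\mathbf g$ be a finite tuple in $\C[[Z]]$, algebraically independent over $\C(Z)$.

Then there is no sequence of nonzero polynomials $P_k$ over $L$, of bounded degree and with coefficients of degree $O(N_k)$, such that $P_k(\mathbf g(\alpha_k))=0$ for all $k$.
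\end{lem}
\begin{proof}
Suppose that there is one. The sets $\{k:Q(\alpha_k)\ne0\}$, for $Q\neq0$, are infinite and closed under finite intersection. So they belong to a non-principal ultrafilter, to which ``almost all $k$'' will refer. The corresponding ultrapower of $\C((t))$ is a field. In it, the class $\alpha$ of $(\alpha_k)$ is algebraically independent over $\C$, and the class $P$ of $(P_k)$ is a nonzero polynomial with $P(\mathbf g(\alpha))=0$.

Among the coefficients of $P$, choose a maximal family $\beta=(\beta_1,\dots,\beta_q)$, $q\ge0$, which is algebraically independent over $\C(\alpha)$. Inverting some $\beta_i$ if necessary, we may assume that $\ord\beta_{i,k}\ge0$ for almost all $k$.

\emph{Claim: $R(\alpha,\beta)\ne0$ for every nonzero $R\in\C[[Z]][W_1,\dots,W_q]$.}

Suppose that $R(\alpha,\beta)=0$. Let $R$ have order $o$ in $Z$ and degree $\rho$ in $W$. Let $V(T,M)$ be the space of polynomials in $W$ of degree at most $M$ over $\C[[Z]]/(Z)^T$. Its dimension is $\binom{T+n-1}{n}\binom{M+q}{q}$. Multiplication by $R$ embeds $V(T-o,M-\rho)$ in $V(T,M)$. Fix an integer $K\geq1$ and take $T=KM$. As $M\to\infty$, the cokernel has dimension $O(M^{n+q-1})$, which is less than $\binom{M+n+q}{n+q}$ for large $M$. So there is a nonzero $Q\in\C[Z,W]$ of degree at most $M$ in the ideal $(R)+(Z)^{KM}$.

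The tuple $(\alpha,\beta)$ is algebraically independent over $\C$. So for almost all $k$ the element $Q(\alpha_k,\beta_k)\in L$ is nonzero, and
\[
\kappa KMN_k\le\ord Q(\alpha_k,\beta_k)\le\deg Q(\alpha_k,\beta_k)\le cMN_k,
\]
with $c$ independent of $K$ and $M$. Taking $K>c/\kappa$ gives a contradiction and proves the claim.

By the claim and the hypothesis on $\mathbf g$, the tuple $(\alpha,\mathbf g(\alpha),\beta)$ is algebraically independent over $\C$. So $\mathbf g(\alpha)$ is algebraically independent over any algebraic extension of $\C(\alpha,\beta)$. The coefficients of $P$ lie in such an extension, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{indep}]
For large $k$, let $\alpha_k\in L^{2m}$ consist of the $(u,v)$-coordinates of the points $f_i^{\nu_i(k)}(z_i)$. Put $N_k=\exp(k)$, so that $\lambda_i^{\nu_i(k)}\asymp N_k$ for all $i$. By Lemmas~\ref{branch} and~\ref{dense}, $(\alpha_k)$ satisfies the hypotheses of Lemma~\ref{lift}.

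Let $\mathbf g$ be the tuple of germs $A_i,B_i,\Theta_i$ in the statement. Germs with different indices involve disjoint sets of variables, so $\mathbf g$ is algebraically independent over $\C(Z)$ by Proposition~\ref{germs}. By \eqref{fe}, the series in the statement are obtained from $\mathbf g(\alpha_k)$ by an invertible linear map over $L$, with entries of degree $O(N_k)$. A polynomial relation among them would therefore give a sequence $(P_k)$ excluded by Lemma~\ref{lift}.
\end{proof}

\section{Non-degeneracy and a height inequality}

\subsection{The inequality}
Let $Y\subset\A^p$ be an irreducible closed subvariety over $\Qb$ of dimension $n\ge1$. For $0\le i\le n$, let $f_{i,w}$ be a normal form of degree $\lambda_i$ and $z_i(w)$ a point of $\A^2$, both depending on $w\in Y$. We assume that their coefficients and coordinates are among the coordinates of $w$. Put $G_i(w)=G_{f_{i,w}}(z_i(w))$, and $\omega_i=2\partial G_i$ where $G_i>0$.

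We call these data \emph{non-degenerate} if there is a smooth point $w\in Y(\C)$ where all the $G_i$ are positive, and where no tangent vector $\eta\ne0$ satisfies $(\omega_i(\eta))_i\in\C\cdot(G_i(w))_i$.

\begin{prop}\label{ineq}
For non-degenerate data, there are $\varepsilon>0$ and a dense Zariski open set $Y'\subset Y$ such that
\[
\sum_{i=0}^n\hat h_{f_{i,w}}(z_i(w))\ge\varepsilon\,(1+h(w))\qquad(w\in Y'(\Qb)).
\]
\end{prop}
\begin{proof}
\textbf{Step 1: a positive integral.} The hypothesis says that the forms $\partial\log(G_i/G_0)$, $1\le i\le n$, are linearly independent at some point. Near it, $(G_i/G_0)_i$ is a submersion to $\R^n$. So after moving the point slightly, there are positive integers $b_i$ such that all the $b_iG_i$ agree there. The forms $\partial(b_iG_i-b_0G_0)$ are then independent at that point. Hence on a neighborhood $U$ there are holomorphic coordinates $\zeta_i$, centered at the point, with $\operatorname{Re}\zeta_i=b_iG_i-b_0G_0$. Put
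\[
\gamma=\max_ib_iG_i=b_0G_0+\log^+\max_i|e^{\zeta_i}|.
\]
As $G_0$ is pluriharmonic, $(dd^c\gamma)^n$ is the Haar measure of the unit torus in the coordinates $e^{\zeta_i}$. Since $\gamma>0$ on $U$, we get $\int_U\gamma\,(dd^c\gamma)^n>0$.

\textbf{Step 2: intersection numbers.} For $l\ge1$ put $T=(\lambda_0\cdots\lambda_n)^l$. Let $\Phi_l(w)$ be the vector formed by $1$ and, for each $i$, the two coordinates of $f_{i,w}^l(z_i(w))$ raised to the power $b_iT/\lambda_i^l$. By \eqref{rec} and induction, there is an integer $c$, independent of $l$, with the following property. The entries of $\Phi_l$ are polynomials over $\Z$ of degree at most $cT$, and the absolute values of all their coefficients add up to at most $\exp(cT)$.

Let $K\subset\C$ be a number field over which $Y$ is defined. Choose a normal, generically smooth projective model $\mathcal Y_l$ over $\mathcal O_K$, birational to $Y$, on which the inclusion in $\P^p$ and the map $[\Phi_l]$ to $\P^{2n+2}$ are morphisms. On it consider $\bar H=\mathcal O_{\P^p}(1)$ and $\bar L_l=\frac1T[\Phi_l]^*\mathcal O(1)$. We metrize them so that the first homogeneous coordinates have Green functions
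\[
1+\tfrac12\log(1+\|w\|_2^2)\qquad\text{and}\qquad\gamma_l=\tfrac1T\log\|\Phi_l(w)\|_2\ge0 .
\]
Both bundles are nef, and $h_{\bar H}\ge1+h$.

We have $\gamma_l\to\gamma$ locally uniformly on $U$. By \eqref{pos}, Step 1 and the Bedford--Taylor convergence theorem, there is $c_1>0$ such that for all large $l$
\[
\bar L_l^{n+1}\ge\int_U\gamma_l\,(dd^c\gamma_l)^n\ge c_1 .
\]
Homogenize the entries of $\Phi_l$ in degree $cT$. Their base ideal on $\mathcal Y_l$ defines a section of $T(c\bar H-\bar L_l)$, of norm at most $1$ by the choice of $c$. Applying \eqref{pos} $n$ times gives
\[
\bar L_l^n\cdot\bar H\le c^n\bar H^{n+1}.
\]
The right side does not depend on $l$, by the projection formula. So Theorem~\ref{yuan} provides a rational $\varepsilon_1>0$, \emph{independent of $l$}, such that for each large $l$ we have $h_{\bar L_l}\ge\varepsilon_1(1+h)$ on a dense open subset of $Y$.

\textbf{Step 3: canonical heights.} By Lemma~\ref{hcomp}, with $c_2$ independent of $l$ and $w$,
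\[
h_{\bar L_l}(w)\le\sum_i\frac{b_i}{\lambda_i^{l}}\,h\bigl(f_{i,w}^l(z_i)\bigr)+\frac{\log(2n+3)}{2T}
\le\sum_ib_i\hat h_{f_{i,w}}(z_i)+\frac{c_2}{2^l}(1+h(w)).
\]
It remains to fix a large $l$ with $c_22^{-l}\le\varepsilon_1/2$.
\end{proof}

\subsection{Fibered powers}
Let $m\ge2$, let $f_1,\dots,f_m$ be normal forms and let $X\subset(\A^2)^m$ be irreducible. Write $\pi_J$ for the projection to the factors in $J$, and $L_\infty$ for the line at infinity. We call $(f_1,\dots,f_m;X)$ \emph{admissible} if:
\begin{itemize}
\item[(i)] the pairs $(f_i,\pi_i)$ on $X$ are pairwise inequivalent;
\item[(ii)] $\dim X=m-1$, and $\dim\pi_J(X)\ge\#J$ for all $J\subsetneq\{1,\dots,m\}$;
\item[(iii)] the closure of $X$ in $(\P^2)^m$ meets $(L_\infty)^m$.
\end{itemize}
We shall use Rado's theorem \cite{Ra}: given subspaces $E_i$ of a finite-dimensional vector space with $\dim\sum_{i\in J}E_i\ge\#J$ for all $J$, one can choose linearly independent vectors, one in each $E_i$.

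Fix $m,d,e$. The tuples $(f_1,\dots,f_m;X)$ with $\deg f_i\le d$ and $\deg X\le e$, admissible or not, are parametrized by a scheme $\mathcal P$ of finite type over $\Qb$. It is a finite disjoint union of products of coefficient spaces with open subsets of Hilbert schemes of $\P^{2m}$.

Let $S\subset\mathcal P$ be a smooth irreducible affine locally closed subvariety. Let $\mathcal X\subset S\times(\A^2)^m$ be the universal family, which is flat with geometrically integral fibers. Put $N=\dim S+1$, and let $Y$ be the $N$-th fibered power of $\mathcal X$ over $S$. It is an irreducible affine variety of dimension
\[
\dim S+N(m-1)=Nm-1
\]
when the fibers have dimension $m-1$. It carries $Nm$ marked points $z_i^{(j)}$, and we attach the map $f_i$ to $z_i^{(j)}$.

\begin{prop}\label{nondeg}
If some $s\in S(\C)$ is admissible, then these data on $Y$ are non-degenerate.
\end{prop}
\begin{proof}
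Write $X=\mathcal X_s$. On $\mathcal X$ put $\mathbf G=(G_1,\dots,G_m)$ and $\omega=2\partial\mathbf G$. Let $\Omega$ be the set of smooth points $z\in X$ at which all $G_i>0$ and $\omega:T_zX\to\C^m$ is injective. By flatness, $\mathcal X\to S$ is smooth at every smooth point of $X$. For $z\in\Omega$ consider the vector space
\[
K_z=\{(\xi,c)\in T_sS\times\C:\ \omega(\eta)=c\,\mathbf G(z)\text{ for some lift }\eta\in T_{(s,z)}\mathcal X\text{ of }\xi\}.
\]
It suffices to show that each $(\xi,c)\ne0$ lies outside some $K_z$. Indeed $T_sS\times\C$ has dimension $N$, so there are then $z^{(1)},\dots,z^{(N)}\in\Omega$ with $\bigcap_jK_{z^{(j)}}=0$. The point $(s,z^{(1)},\dots,z^{(N)})\in Y$ has the required property, by the injectivity of $\omega$ on each $T_{z^{(j)}}X$.

Fix $(\xi,c)\ne0$. The vector $\xi$ gives a deformation of each $f_i$. Choose a very general point $z_*\in X$. By (iii) there is an irreducible curve $\Gamma\subset X$ through $z_*$ with a branch $z(t)$ on which all the $\pi_i$ have a pole. The sets $\Conj(f_i,f_j)$ are countable, so by (i) and the choice of $z_*$ the pairs remain inequivalent on $\Gamma$. Thus Theorem~\ref{indep} applies.

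On $TX$ we have $\omega_i=A_i\,dx^{(i)}+B_i\,dy^{(i)}$, where $x^{(i)},y^{(i)}$ are the coordinates of the $i$-th factor. In an algebraic frame near $z_*$, the determinant of $\omega_1,\dots,\omega_{m-1}$ is a polynomial in the $A_i,B_i$ with coefficients regular at $z_*$. By (ii) and Rado's theorem, these coefficients do not all vanish at $z_*$. By Theorem~\ref{indep} the determinant is nonzero on the branch. So $z(t)\in\Omega$ for small $t\ne0$.

\textbf{Case 1: $c=0$.} Then $\xi\ne0$. On the smooth locus of $X$ consider the vector bundle of rank $m$ with fibers
\[
T_z^\xi=\{(\tau,\eta)\in\C\times\C^{2m}:(\tau\xi,\eta)\in T_{(s,z)}\mathcal X\}.
\]
On it, $\omega_i=A_i\,dx^{(i)}+B_i\,dy^{(i)}+\Theta_i\tau$. Let $E_i\subset(T_{z_*}^\xi)^*$ be spanned by $dx^{(i)}$ and $dy^{(i)}$, together with $\tau$ if the deformation of $f_i$ is nonzero. Rado's condition holds for proper subsets $J$, by (ii).

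We check that $\sum_iE_i$ is the whole dual space. This is clear if some deformation is nonzero. Otherwise $\xi$ is a nonzero tangent vector to the Hilbert scheme, that is, a nonzero section of the normal sheaf of the projective closure of $X$. That sheaf is torsion free, so the section does not vanish at the general point $z_*$. This means that $(1,0)\notin T_{z_*}^\xi$, so the coordinate forms span the dual.

As before, Rado's theorem and Theorem~\ref{indep} show that $\omega_1,\dots,\omega_m$ are independent on $T^\xi_{z(t)}$ for small $t\ne0$. Hence $(\xi,0)\notin K_{z(t)}$.

\textbf{Case 2: $c\ne0$.} Let $U\subset\Omega$ be a small ball around a point of the branch. On $U$ there is a relation $\sum_i\rho_i\omega_i|_{TX}=0$ with $\rho=(\rho_i)$ holomorphic and nowhere zero. At each point it is unique up to a scalar. Let $\eta$ be a holomorphic lift of $\xi$ along $U$. If $(\xi,c)\in K_z$ for all $z\in U$, then
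\[
c\sum_i\rho_iG_i=\sum_i\rho_i\,\omega_i(\eta).
\]
The right side is holomorphic. Applying $\bar\partial$ and conjugating, we get $\sum_i\bar\rho_i\omega_i|_{TX}=0$. By uniqueness, the holomorphic map $[\rho]:U\to\P^{m-1}$ takes real values, so it is constant. Hence the $\omega_i|_{TX}$ satisfy a linear relation on $U$ with constant coefficients $c_i$, not all zero. By analytic continuation along the branch,
\[
\sum_ic_i\Bigl(A_i\frac{dx^{(i)}}{dt}+B_i\frac{dy^{(i)}}{dt}\Bigr)=0 .
\]
No $\pi_i$ is constant on $\Gamma$, so this is a nontrivial relation over $L$. It contradicts Theorem~\ref{indep}.
\end{proof}

\begin{prop}\label{key}
Given $m,d,e$, there are $\varepsilon>0$ and $D$ with the following property. For every admissible $(f_1,\dots,f_m;X)$ over $\C$ with $\deg f_i\le d$ and $\deg X\le e$, some polynomial of degree at most $D$ vanishes on the periodic points of $X$ but not on $X$. If the data are defined over $\Qb$, it can be chosen over $\Qb$ and vanishing on
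\[
\Bigl\{z\in X(\Qb):\sum_i\hat h_{f_i}(z_i)\le\varepsilon\bigl(1+\max_ih_0(f_i)\bigr)\Bigr\}.
\]
\end{prop}
\begin{proof}
By Noetherian induction, it suffices to find constants valid on a dense open subset $S$ of any given irreducible closed subvariety of $\mathcal P$. We may assume that $S$ is smooth and affine and has an admissible complex point.

Propositions~\ref{nondeg} and~\ref{ineq} give $\varepsilon_0>0$ and a nonzero regular function $Q$ on $Y$ such that
\[
\sum_{i,j}\hat h_{f_i}(z_i^{(j)})\ge\varepsilon_0\bigl(1+\max_ih_0(f_i)\bigr)
\]
at all algebraic points where $Q\ne0$. Write $Q$ as a polynomial in $z^{(1)},\dots,z^{(N)}$ over $\mathcal O(S)$, of degree $D$ say. Shrink $S$ so that $Q$ vanishes identically on no fiber, and put $\varepsilon=\varepsilon_0/(2N)$.

Fix $s\in S(\C)$ and let $\Sigma\subset X=\mathcal X_s$ be either of the two sets in the statement. Then $Q_s$ vanishes on $\Sigma^N$. For points of small height this follows from the inequality. For periodic points, note that the locus in $Y$ where all marked points are fixed by a given iterate is a subvariety over $\Qb$, and $Q$ vanishes at all its algebraic points.

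We conclude by a standard argument (compare \cite{DGH}). Let $j\geq0$ be maximal such that, for some $z^{(1)},\dots,z^{(j)}\in\Sigma$, the function $Q_s(z^{(1)},\dots,z^{(j)},\cdot)$ is not identically zero on $X^{N-j}$. Then $j<N$. Fix general values of the last $N-j-1$ variables, algebraic in the arithmetic case. The resulting polynomial in $z^{(j+1)}$ is nonzero on $X$, and it vanishes on $\Sigma$ by maximality.
\end{proof}

\section{Proof of Theorems~\ref{A}, \ref{B} and~\ref{C}}

We prove the three theorems together with their versions for small height. For $f$ of H\'enon type over $\Qb$, let $h(f)$ be the infimum of $h_0$ over the normal forms conjugate to $f$ or $f^{-1}$.

\begin{thm}\label{small}
Given $m,d,e$, there are $\varepsilon>0$ and $D$ such that the following holds for automorphisms of H\'enon type of degree at most $d$, all data being defined over $\Qb$.
\begin{enumerate}
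\item If $f$ and $g$ have no common iterate, then
\[
\bigl\{z\in\A^2(\Qb):\hat h_f(z)+\hat h_g(z)\le\varepsilon\,(1+h(f)+h(g))\bigr\}
\]
lies in the union of at most $D$ points and of shared mirrors of total degree at most $D$.
\item If $f_1,\dots,f_m$ and $X$ are as in Theorem~\ref{C}, then
\[
\Bigl\{z\in X(\Qb):\sum_i\hat h_{f_i}(z_i)\le\varepsilon\,\bigl(1+\min_ih(f_i)\bigr)\Bigr\}
\]
lies in a union of weakly special subvarieties of $X$ of total degree at most $D$.
\end{enumerate}
For data over $\C$, the same conclusions hold for $\Per(f)\cap\Per(g)$ and for $X\cap\Per(F)$.
\end{thm}
\begin{proof}
Call the points under consideration \emph{small}. Suppose that $X$ is irreducible of bounded degree and carries pairs $(g_j,\rho_j)$, where each $g_j$ is one of the given maps or its inverse, and each $\rho_j$ is the projection to a factor $\A^2$. Conjugate $g_j$ to a normal form by some $\psi_j$ of degree at most $d$. The closure of the image of $X$ under $(\psi_j\rho_j)_j$ has bounded degree. Call the family of pairs \emph{admissible} if this closure is admissible for these normal forms.

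In that case we can pull back the polynomial of Proposition~\ref{key}. By \eqref{hconj} and B\'ezout's theorem, the small points of $X$ then lie in proper irreducible subvarieties of $X$ of bounded total degree. Here the permitted height is a fixed positive multiple of $1+\max_jh(g_j)$.

(1) In the arithmetic case, assume by symmetry that $h(f)\ge h(g)$. On $\A^2$, the pairs $(f,\mathrm{id})$, $(f^{-1},\mathrm{id})$ and $(g,\mathrm{id})$ are pairwise inequivalent, as there is no common iterate. Conditions (ii) and (iii) hold because the $\psi_j$ are automorphisms. So the small points lie on a curve of bounded degree.

Let $\iota:C\to\A^2$ be the inclusion of a component. If $(f,\iota)$ is equivalent to both $(f^{-1},\iota)$ and $(g,\iota)$, then $C$ is a shared mirror by Corollary~\ref{conjcor}(3). Otherwise $(f,\iota)$ and one of these two pairs form an admissible family, and $C$ contains a bounded number of small points.

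(2) By induction on $\dim X$, it suffices to find an admissible family on any $X$ which is not weakly special. Among the indices $i$ with $\pi_i$ nonconstant on $X$, declare $i$ and $j$ related if $(f_i,\pi_i)$ is equivalent to $(f_j,\pi_j)$ or to $(f_j^{-1},\pi_j)$. This is an equivalence relation. For a representative $i$ of each class, let $V_i$ be the closure of $\pi_i(X)$ if that is a mirror of $f_i$, and $V_i=\A^2$ otherwise. Then $X$ lies in a weakly special variety of dimension $\sum\dim V_i$, so $\dim X<\sum\dim V_i$.

Let $\mathcal E$ consist of the pairs $(f_i,\pi_i)$ for all representatives $i$, and of the pairs $(f_i^{-1},\pi_i)$ for those with $V_i=\A^2$. They are pairwise inequivalent, by Corollary~\ref{conjcor}(3), and $\#\mathcal E>\dim X$. For $J\subset\mathcal E$, let $I(J)$ be the set of indices occurring in $J$. Call $J$ \emph{dependent} if $\#J>\dim\pi_{I(J)}(X)$.

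Choose a dependent $J$ with $\#I(J)$ minimal, and then with $\#J$ minimal. Then $\#J\ge2$ and no proper subset of $J$ is dependent. So $J$ satisfies (i) and (ii).

Put $I=I(J)$. We claim that $\#I<\#J$. Otherwise $\#I=\#J\ge2$. As at most one map has a mirror, some $i\in I$ has $V_i=\A^2$. Replace an element of $J$ with index different from $i$ by the second pair with index $i$. The new set is dependent and has fewer indices, a contradiction.

By the claim, choosing one pair of $J$ for each index of a set $I'\subset I$ gives a proper subset of $J$. So $\dim\pi_{I'}(X)\ge\#I'$ for all $I'\subset I$. Apply Rado's theorem in the cotangent space at a general point of $X$. It gives linear forms $l_i$ on $\A^2$ such that $(l_i\circ\pi_i)_{i\in I}:X\to\A^I$ is dominant. Hence there is a sequence in $X(\C)$ along which all the $\pi_i$, $i\in I$, tend to infinity. The $\psi_j$ are proper, so (iii) holds and $J$ is admissible.
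\end{proof}

\begin{proof}[End of proof of Theorems~\ref{C} and~\ref{B}]
By Theorem~\ref{small}(2), the set $X\cap\Per(F)$ lies in weakly special subvarieties of $X$ of bounded total degree. Discard those with no periodic point. The others are special. Periodic points are Zariski dense in them, since they are dense in $\A^2$ \cite{BLS} and in every mirror \cite[Proposition 7.1]{DF}. This proves Theorem~\ref{C}. For $m=1$ the proper special subvarieties are the periodic points and the mirrors, which gives Theorem~\ref{B}.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{A}]
If $f$ and $g$ have a common iterate, Corollary~\ref{conjcor}(2) gives alternative (1). If not, Theorem~\ref{small}(1) gives alternative (2), because $C\cap\Per(f)=C\cap\Per(g)$ for every shared mirror $C$. The set $\Per(f)\cap\Per(g)$ is infinite in case (1), and in case (2) when $k\ge1$. Finally, a shared mirror forces both Jacobians to be roots of unity.
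\end{proof}

\end{document}
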